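\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand\A{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\cY{\mathcal Y}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\Gm{\mathbb G_m}
\newcommand\wY{\widetilde Y}
\newcommand\wPhi{\widetilde\Phi}
\newcommand\hY{\widehat Y}
\newcommand\To{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bl}{Bl}
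\DeclareMathOperator{\tr}{tr}
\newcommand\RG{\mathrm R\Gamma}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newenvironment{rmk}{\medskip\noindent\textbf{Remark}.}{\par}

\title{Calabi-Yau 3-folds from a single stable point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} \noindent
We prove a 3-dimensional counterpart of Mukai's theorem on 2-dimensional moduli spaces of sheaves on K3 surfaces.
Suppose that a 3-dimensional moduli space of semistable objects in a Calabi-Yau 3-category contains \emph{one} stable object with no extensions by the others.
Then, for generic stability, the moduli space is a Calabi-Yau 3-fold with canonical singularities, and the category is a noncommutative crepant resolution of it.
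Strictly semistable objects are allowed, and no universal family is needed.
In particular every dual of a genus one, K3 or abelian fibration of a Calabi-Yau 3-fold gives a derived equivalence, whatever the singular fibres.
When the dual is nodal, the resolution is a non-K\"ahler small resolution with a Brauer class.
\end{abstract}
\maketitle

\tableofcontents

\section{Statement of result} \label{statement}
We give a criterion for a noncommutative Calabi-Yau 3-fold to come from geometry, and we identify the geometry it comes from.
The criterion is a condition on a single stable object.
An outline of the proof, and a comparison with earlier work, can be found in Section \ref{back}. \medskip

By a \emph{$CY_3$ category} we mean an indecomposable smooth and proper dg category $\cC$ whose Serre functor is isomorphic, as a dg functor, to $[3]$.
\emph{Moduli spaces of semistable objects} of $\cC$ are defined in Section \ref{moduli}. They include the moduli spaces of Gieseker semistable sheaves, and the proper moduli spaces of Bridgeland semistable objects. Their points are the polystable objects.

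A \emph{noncommutative crepant resolution} of a normal Gorenstein 3-fold $Y$ is a coherent Cohen-Macaulay sheaf of algebras $\A$, with centre $\cO_Y$, which is Azumaya in codimension one and has global dimension 3 at every closed point.
Its generic Brauer class may be nonzero, so this is the twisted version \cite{SV} of Van den Bergh's notion \cite{VdB}.
As one does for Brauer classes, we allow $\A$ to be given only on an \'etale cover, with its module categories glued on overlaps. We write $D(Y,\A)$ for the resulting derived category.

\begin{thmA}
Let $M$ be a moduli space of semistable objects in a $CY_3$ category $\cC$, and let $Y_0\subset M$ be an integral closed subspace of dimension at least $3$.
Suppose that $Y_0$ contains a stable object $P$ such that
$$
\Ext^1(P,E)=0\quad\text{for every other point }E\text{ of }Y_0.
$$
Then there is a projective birational morphism $Y\to Y_0$ such that
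\begin{enumerate}
\item $Y$ is a normal $\Q$-factorial 3-fold with canonical singularities and $\omega_Y\cong\cO_Y$;
\item $Y$ has a noncommutative crepant resolution $\A$, Azumaya precisely over the smooth locus, and there is an equivalence $\cC\simeq D(Y,\A)$.
\end{enumerate}
If stability is generic then $Y=Y_0$, and its singular points are precisely the strictly semistable objects.
\end{thmA}

The skyscraper sheaves of a smooth projective Calabi-Yau 3-fold satisfy the hypothesis, as do the simple $\A$-modules at Azumaya points of a projective pair $(Y,\A)$. So the criterion is also necessary for $\cC$ to come from projective geometry.
For sheaves on the fibres of a fibration it can be checked on one smooth fibre.

\begin{thmB}
Let $X$ be a smooth projective 3-fold with $\omega_X\cong\cO_X$, and let $X\to B$ be a surjection with connected fibres onto a normal projective curve or surface.
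Let $N$ be a 3-dimensional irreducible component of a relative moduli space of semistable sheaves on the fibres.
Suppose that $N$ contains a stable sheaf, and that $N\to B$ is surjective with connected general fibre.

Then there is a projective birational morphism $Y\to N$ and an equivalence
$$
D(X)\ \simeq\ D(Y,\A),
$$
with $Y$ and $\A$ as in Theorem A.
Here $Y$ is projective, $\A$ is globally defined, and $H^1(\cO_Y)=0$ if $H^1(\cO_X)=0$.
\end{thmB}

This covers the Jacobian of any genus one fibration, the dual of any abelian fibration, and the Mukai duals of any K3 fibration.
The fibres may be reducible or multiple, and the fibration need not be flat.

In general $\A$ cannot be traded for a Brauer class on a resolution of $Y$; there is an example in Section \ref{fib}. For mild singularities it can, but one has to give up the K\"ahler condition.

\begin{thmC}
In Theorem A or B, suppose that $Y$ has only ordinary double points or, more generally, that it admits small resolutions \'etale locally.
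Then there is a small resolution $\hY\to Y$ and a class $\alpha\in H^2_{\text{\rm\'et}}(\hY,\cO^\times)$ such that $D(Y,\A)\simeq D(\hY,\alpha)$.
Unless $Y$ is smooth, $\hY$ is non-K\"ahler.
\end{thmC}

\smallskip\noindent\textbf{Conventions.}
The ground field is $\C$, and a 3-fold is allowed to be an algebraic space.
All dg categories are pretriangulated and idempotent complete.
We use $D(\ \cdot\ )$ for bounded derived categories with coherent cohomology.
Two objects are \emph{orthogonal} if all Ext groups between them vanish.

\section{Background}\label{back}
Nothing in this section is used in the proofs, which start in Section \ref{moduli}.

\subsection*{The short version}
We work on the moduli \emph{stack} $\cY\to Y$, where there is always a universal object. It gives a Fourier-Mukai functor $\Phi$ from $\cC$ to complexes on $\cY$. There are three steps.

In dimension 3, two semistable objects with no homomorphisms in either direction have only $\Ext^1$ and $\Ext^2$. So their orthogonality can fail only along a divisor, and the single object $P$ is enough to show that this divisor is empty.
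From this we deduce that a stable object is a Jordan-H\"older factor of only finitely many points of $Y$ (Section \ref{orth}).

Next, the Yoneda product defines a holomorphic 3-form on $Y$. Integration against it recovers Serre duality on $\cC$, so $\Phi$ is faithful (Section \ref{trace}).

Finally, two algebras live at each point $y\in Y$. The noncommutative deformations of the Jordan-H\"older factors give an algebra $\Lambda$, which a priori need not be noetherian. The endomorphisms of the tautological bundle on $\cY$ give an order $A$ over $\widehat\cO_{Y,y}$, which a priori need not have finite global dimension. Faithfulness forces $\Lambda=A$, and this algebra is the resolution (Section \ref{equiv}).

\subsection*{The longer version}
Mukai \cite{Mu2} showed that a compact 2-dimensional moduli space of stable sheaves on a K3 surface is again a K3 surface. The two are derived equivalent, after a twist by a Brauer class when there is no universal sheaf \cite{Ca2}.
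Physicists expect in the same way to recover a Calabi-Yau 3-fold as the moduli space of its stable D0-branes; see \cite{As}, and \cite{Ba} for a mathematical formulation. The difficulty is that moduli spaces on 3-folds have no reason to be smooth, or even normal.

Bridgeland and Maciocia \cite{BM} overcame this using the intersection theorem of commutative algebra. They proved Theorem B, with $Y=N$ smooth and no twisting, when the fibration is flat and $N$ is \emph{fine}; see also \cite{Th}. Their method went on to give the equivalences of \cite{BKR, Br}. It needs every object of the family to be stable.

On a K3 surface one removes the strictly semistable sheaves of a primitive class by perturbing the stability condition. On a 3-fold this is often impossible, since the Jordan-H\"older factors can be numerically proportional.
What happens then has been worked out by studying the singular fibres explicitly.
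C\u ald\u araru \cite{Ca1} treated Jacobians of flat genus one fibrations whose singular fibres have type $I_1$, $I_2$ or $II$.
Addington \cite{Ad} treated the intersection of four quadrics in $\PP^7$.
Calabrese and Thomas \cite{CT}, using \cite{Ku}, treated a pencil of cubic fourfolds containing a plane. Their 3-fold is fibred over $\PP^2$ by intersections of two quadrics, and its partner is birational to the relative $\Pic^2$.
In each case the partner is a small resolution of a nodal 3-fold, twisted by a Brauer class, and in \cite{Ad, CT} it is shown to be non-K\"ahler. Such spaces now also appear as string backgrounds \cite{KKSS}.
For related twisted dualities, under hypotheses on the singular fibres, see \cite{DP, HS}.

The motivation of \cite{CT} was to make a noncommutative Calabi-Yau 3-fold commutative. Theorem A says when this can be done and to what extent. Theorem C shows that the non-K\"ahler outcome is forced whenever the moduli space is nodal.

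Several of our tools are adapted from elsewhere. The local quiver description in Section \ref{local} is a version of the one in \cite{To}. Lemma \ref{arcs} is a form of Langton's elementary modification \cite{La}. Constructing noncommutative resolutions from covariants on a quotient stack is the method of \cite{SV}, where the stack is smooth; ours is not assumed to be.

\section{Moduli spaces} \label{moduli}
Fix a $CY_3$ category $\cC$. We use the following standard facts; see \cite{TV}.
Any dg functor from $\cC$ or $\cC^{\mathrm{op}}$ to perfect complexes of vector spaces is (co)representable.
The relative $\RHom$ between two families of objects of $\cC$ is a perfect complex on the base, compatible with basechange.
Objects with no negative self-Exts form an algebraic stack.

Serre duality, which also holds in families, is given by traces
$$
\tr_\cC\colon\Ext^3(E,E)\To\C\quad\text{with}\quad\tr_\cC(ab)=\tr_\cC(ba).
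$$
The Euler form $\chi$ is skew, and $K_{\mathrm{num}}(\cC)$ has finite rank.

\subsection{Stability}
A \emph{notion of stability} is a class of objects of $\cC$, called \emph{stable}, with the following two properties.
\begin{itemize}
\item If $S,S'$ are stable then $\Ext^{<0}(S,S')=0$, while $\Hom(S,S')$ is $\C$ if $S\cong S'$ and is $0$ otherwise.
\item Some homomorphism $K_{\mathrm{num}}(\cC)\to\mathbb R$, the \emph{mass}, is positive on all stable objects.
\end{itemize}
Iterated extensions of stable objects are called \emph{semistable}. They form a finite length abelian category whose simple objects are the stable ones. It is the heart of a bounded t-structure on the triangulated subcategory that it generates. We refer to Jordan-H\"older factors simply as \emph{factors}.

Let $\cM$ be a finite type open substack of the stack of objects. Suppose that its objects are semistable, and that together with any object it contains all semistable objects with the same factors. If $\cM$ has a proper good moduli space $\pi\colon\cM\to M$ in the sense of \cite{Al}, we call $M$ a \emph{moduli space of semistable objects}.
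Examples come from Gieseker stable sheaves of a fixed reduced Hilbert polynomial \cite{Si}. Others come from Bridgeland stable objects of a fixed phase, provided that semistability is open and bounded \cite{AHH, BLM}.

Since there are no negative Exts, $\cM$ has affine diagonal. So the slice theorem \cite[Theorem 4.12]{AHR} applies to $\cM$ and its closed substacks: \'etale locally on the good moduli space, they are quotients of affine schemes by the stabiliser of a given closed point.
By the Rees construction, maps $[\mathbb A^1/\Gm]\to\cM$ correspond to weighted filtrations of semistable objects by semistable subobjects. The Hilbert-Mumford criterion then identifies the closed points of $M$ with the polystable objects. The stable ones form an open subspace $M^s$, over which $\pi$ is a $\Gm$-gerbe. We write $\cU$ for the universal object on $\cM$.

Now let $Y_0$ and $P$ be as in Theorem A. We say that stability is \emph{generic} if, for every class $e\in K_{\mathrm{num}}(\cC)$ and every factor $S$ of a point of $Y_0$,
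\begin{equation}\label{generic}
\chi(e,P)=0\ \Longrightarrow\ \chi(e,S)=0.
\end{equation}

\begin{lem}\label{perturb}
One can change the notion of stability, replacing $Y_0$ by a projective birational modification, so that the hypotheses of Theorem A still hold and stability is generic.
\end{lem}

\begin{proof}
We may assume that $\cM$ is connected. Take $e$ with $\chi(e,P)=0$, and put $\theta=\chi(e,\ \cdot\ )$ and $\cL=\det\RHom(e,\cU)$.
The locus $\cM'\subset\cM$ of points which are $\cL$-semistable relative to $M$ is open. It has the good moduli space
$$
M'=\Proj_M\bigoplus_{k\ge0}\pi_*\cL^k,
$$
which is projective over $M$.
The weight of $\cL$ on a filtration with graded pieces $E_j$ is $\sum j\,\theta(E_j)$. So by the Hilbert-Mumford criterion, exactly as in \cite{Ki}, $\cM'$ consists of the objects which are $\theta$-semistable in the abelian category of semistable objects.

Take the $\theta$-stable objects, on which $\theta$ vanishes, as the new stable objects. Then $M'$ is a moduli space of semistable objects, and $M'\to M$ is an isomorphism over $M^s$. The proper transform of $Y_0$ satisfies the hypotheses with the same $P$, because its objects are extensions of factors of points of $Y_0$.
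Now repeat, letting $e$ run through a rational basis of $\{e\colon\chi(e,P)=0\}$. The vanishing achieved at each step persists, since new stable objects are extensions of old ones.
\end{proof}

From now on stability is generic and $Y=Y_0$. Put $Y^s=Y\cap M^s$, and let $\cY\subset\cM$ be the reduced closure of $\pi^{-1}(Y^s)$. This is an integral stack with good moduli space $\pi\colon\cY\to Y$.

The objects of $\cY$ all have the same numerical class, and so the same mass. Therefore a stable point of $Y$ is not a factor of any other point, and only finitely many points have all their factors in a given finite set.
Applying \eqref{generic} twice gives
\begin{equation}\label{chi0}
\chi(S,S')=0\quad\text{for any factors }S,S'\text{ of points of }Y.
\end{equation}

A good moduli space morphism admits a section after an alteration \cite[Theorem 1.1]{BES}. So we can fix a smooth projective variety $\wY$ and a map
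\begin{equation}\label{alt}
g\colon\wY\To\cY
\end{equation}
such that $\pi g$ is surjective and generically finite.

At a closed point $\bigoplus S_i\otimes V_i$ of $\cY$, with the $S_i$ stable and distinct, the stabiliser is $\prod\GL(V_i)$. Let $\Lin(\cY)$ be the category of perfect complexes on $\cY$ whose derived fibre at each closed point has cohomology a direct sum of copies of the representations $V_i^\vee$. Our functor is
$$
\Phi\colon\cC\To\Lin(\cY),\qquad\Phi(E)=\RHom(E,\cU)^\vee.
$$
We also write $\wPhi=g^*\Phi\colon\cC\to D(\wY)$.

\subsection{The local model}\label{local}
Fix a closed point $y\in Y$, corresponding to $E_y=\bigoplus_{i=1}^rS_i\otimes V_i$. Put
$$
d_i=\dim V_i,\qquad d=\sum d_i,\qquad G=\prod\GL(V_i),\qquad R=\widehat\cO_{Y,y}.
$$
By the slice theorem $\cY\times_Y\Spec R=[W/G]$, where $W$ is affine of finite type over $R=\cO(W)^G$. The only closed orbit is a fixed point $o$.
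Since $\Spec R\to Y$ is a regular morphism, $W$ is reduced and the part lying over $Y^s$ is dense. That part is a $G/\Gm$-torsor over its image in $\Spec R$. So the components of $W$ correspond bijectively to those of $\Spec R$, the \emph{branches} of $Y$ at $y$. They all contain $o$.

The representation $V=\bigoplus V_i$ gives a vector bundle on $[W/G]$. Set
$$
A=\End_{[W/G]}(V).
$$
This is a finite, torsion free $R$-algebra with a trace $\tr\colon A\to R$. If $K=\prod K_j$ is the total ring of fractions of $R$ then each $A\otimes K_j$ is central simple of degree $d$.
An endomorphism is invertible if it is invertible at $o$, so evaluation at $o$ identifies $A/\operatorname{rad}A$ with $\C^r$. Let $N_1,\dots,N_r$ be the corresponding simple left modules.

Because $G$ is reductive and $o$ is the only closed orbit, a perfect complex on $[W/G]$ has a minimal model whose terms are the bundles associated to the cohomology of its fibre at $o$.
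So any $F\in\Lin(\cY)$ restricts to a finite complex of sums of the $V_i^\vee$. Thus $F_y:=\RG([W/G],V\otimes F)$ is a perfect complex of $A$-modules, and
\begin{equation}\label{morita}
\RHom_{[W/G]}(F,F')=\RHom_A\big(F_y,\RG(V\otimes F')\big)
\end{equation}
for any quasi-coherent $F'$. We write $\Phi_y(E)=\Phi(E)_y$.

Let $D_{\mathrm{fl}}(A)$ be the bounded derived category of finite length $A$-modules. By the Artin-Rees lemma it is the full subcategory of $D(A)$ of complexes with finite length cohomology. By representability there is an exact functor $\Psi_y\colon D_{\mathrm{fl}}(A)\to\cC$ with
\begin{equation}\label{adj}
\RHom_\cC(E,\Psi_yN)=\RHom_A(\Phi_yE,N).
\end{equation}
From \eqref{morita} we read off that
\begin{equation}\label{psi}
\Psi_y(N_i)=S_i\quad\text{and}\quad\Psi_y(V_x)=\cU_x,
\end{equation}
where $x$ is any $\C$-point or $\C[\epsilon]$-point of $W$ supported over $y$.

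The iterated extensions of $S_1,\dots,S_r$ form a finite length abelian category. By \cite{Ga} it is the category of finite length discrete modules over a pseudocompact algebra $\Lambda$ whose simple modules are 1-dimensional. As the groups $\Ext^1(S_i,S_j)$ are finite dimensional, $\Lambda$ is a quotient of the completed path algebra of a finite quiver $Q$ with $r$ vertices.

Following $\Psi_y$ by the forgetful functor on $\Lambda$-modules gives an exact functor on finite length $A$-modules which takes each $N_i$ to a line. It is therefore pro-represented by $A$, so it is isomorphic to the forgetful functor. In other words, on modules $\Psi_y$ is restriction along a continuous homomorphism
$$
\rho\colon\Lambda\To A.
$$
After conjugating, we may assume that $\rho$ takes the $i$th vertex to the projection onto $V_i$. The images of the arrows then define a $G$-equivariant map from $W$ to the space $\Rep$ of representations of $Q$ on $\bigoplus V_i$. It takes $o$ to $0$.

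\begin{lem}\label{quiver}\leavevmode
\begin{enumerate}
\item The traces $\tr\rho(a)$, for $a\in\Lambda$, generate a dense subalgebra of $R$.
\item The map $W\to\Rep\times\Spec R$ is a closed embedding.
\item At a geometric point of $W$ over $Y^s$, the representation of $Q$ is simple. In particular $\rho(\Lambda)$ spans each $A\otimes K_j$ over $K_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x$ be a tangent vector at $o$ which maps to zero in $\Rep$. Then $V_x$ is a semisimple $\Lambda$-module, so by \eqref{psi} the self-extension $\cU_x$ of $E_y$ splits. Since $\cY$ is a substack of the stack of objects, $x=0$.
Hence $\C[\Rep]\to\cO(W)/\mathfrak n^k$ is onto for all $k$, where $\mathfrak n$ is the ideal of $o$.

Every component of the reduced scheme $W$ contains $o$, so $\bigcap\mathfrak n^k=0$. Each $G$-isotypic component $H$ of $\cO(W)$ is a finite $R$-module. By Chevalley's lemma, for any $l$ we have $\mathfrak n^k\cap H\subset\mathfrak m_R^lH$ when $k\gg0$. So the image of $\C[\Rep]$ meets $H$ in a dense subspace.
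Nakayama's lemma now gives (2). Taking $H=R$ gives (1), because $\C[\Rep]^G$ is generated by traces of cycles \cite{LP}.

A geometric fibre of $W\to\Spec R$ over $Y^s$ is a single orbit with stabiliser $\Gm$, and it is closed in $\Rep$ by (2). The representation is therefore semisimple with only scalar automorphisms, so it is simple. The last claim follows from Burnside's theorem.
\end{proof}

\section{Orthogonality}\label{orth}
We need the intersection theorem in the following form \cite{BM, BI}. \emph{If a complex of finite free modules of length $s$ over a noetherian local $\C$-algebra has nonzero cohomology of finite length, then the ring has dimension at most $s$. If equality holds and the top cohomology is the residue field, then the ring is regular and there is no other cohomology.} The next lemma is the argument of \cite{BM}.

\begin{lem}\label{smooth}
Let $P'\in Y^s$ be orthogonal to every other object of $\cY$. Then $Y$ is smooth of dimension $3$ at $P'$, and \'etale locally $\Phi(P')$ is the skyscraper sheaf $\cO_{P'}$. Moreover $\Phi$ gives an isomorphism of algebras
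$$
\Ext^*(P',P')\ \cong\ \Ext^*(\cO_{P'},\cO_{P'})={\textstyle\bigwedge^*}\,T_{P'}Y,
$$
inverse to the Kodaira-Spencer map in degree $1$.
\end{lem}

\begin{proof}
Trivialise the gerbe on an \'etale neighbourhood of $P'$, with local ring $\cO$. The complex $\RHom(P',\cU)$ is represented by free $\cO$-modules in degrees $0,\dots,3$, and has finite length cohomology. Its $H^3$ is cyclic, say $\cO/I$.
By Serre duality this gives a map $\cU\otimes\cO/I\to P'\otimes\cO/I$ which is nonzero at the closed point, and so is an isomorphism. Thus the family is constant over $\cO/I$, and $I$ is the maximal ideal. Since $\dim Y\ge3$, the intersection theorem gives the first two claims.

On finite length modules, the right adjoint of $\Phi$ takes $\cO_{P'}$ to $P'$ and acts on $\Ext^1$ by the Kodaira-Spencer map. The counit $\Phi(P')\to\cO_{P'}$ is nonzero and hence an isomorphism. This gives the last claim.
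\end{proof}

The lemma applies to $P$. Indeed, if $E\not\cong P$ is an object of $\cY$ then $\Hom(P,E)$, $\Hom(E,P)$ and $\Ext^1(P,E)$ all vanish, and $\chi(P,E)=0$.

\begin{prop}\label{homorth}
If $E,F$ are objects of $\cY$ with $\Hom(E,F)=0=\Hom(F,E)$, then they are orthogonal.
\end{prop}

\begin{proof}
Let $U\subset\cY\times\cY$ be the open locus where both Hom groups vanish. Over $U$ the universal $\RHom$ is locally a map between two bundles of equal rank, in degrees 1 and 2. So the non-orthogonal pairs form the zero locus $Z\subset U$ of a determinant.
Apart from the point $(P,P)$, the slice $\{P\}\times\cY$ lies in $U\setminus Z$. As $\cY\times\cY$ is integral, $Z$ is therefore either empty or of pure codimension one.

The closure $\overline Z$ meets $\{P\}\times\cY$ in at most the point $(P,P)$. There $\cY\times\cY$ is smooth by Lemma \ref{smooth}, so $\overline Z$ is a Cartier divisor. It cannot meet a 3-dimensional slice in an isolated point, so it misses $\{P\}\times\cY$ altogether.

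Now $\cY$ is universally closed over $\C$, because $\pi$ is universally closed and $Y$ is proper. So the first projection of $\overline Z$ is a proper closed subset of $\cY$. By Serre duality $Z$ is symmetric, so the same holds for the second projection. Thus $\overline Z$ has codimension at least two, and is empty.
\end{proof}

\begin{cor}\label{factors}
If two points of $Y$ have no common factor, then all factors of one are orthogonal to all factors of the other. In particular Lemma \ref{smooth} applies at every point of $Y^s$. \qed
\end{cor}

To deal with points that do share factors, we look for good non-closed points of $\cY$ over them. By an \emph{arc} we mean a map $\Spec\C[[t]]\to\cY$ whose generic point lies over $Y^s$. Its \emph{special object} is the object at $t=0$.

\begin{lem}\label{arcs}
Fix a branch of $Y$ at $y$.
\begin{enumerate}
\item There is an arc over this branch with special object $E_y$.
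\item Let $\Sigma$ be a set of stable objects which omits some factor of $y$. Then there is an arc over this branch whose special object $E$ lies over $y$ and has no quotient in $\Sigma$. If $\Sigma$ contains some factor of $y$, we can also arrange that $E$ has a subobject in $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), normalise a formal curve through $o$ which lies in the given component of $W$ and whose generic point lies over $Y^s$.

Pulling back $V$ gives a $\C[[t]]$-lattice $L=\bigoplus L_i$ with an action of $\Lambda$, in which the arrows vanish mod $t$. Let $L'\subset L$ be the $\Lambda$-invariant sublattice generated by the $L_i$ with $S_i\notin\Sigma$. It has full rank by Lemma \ref{quiver}(3).
Changing basis from $L$ to $L'$ moves our $\C(\!(t)\!)$-point of $W$ by an element of $G(\C(\!(t)\!))$. The arrows still have entries in $\C[[t]]$, so by Lemma \ref{quiver}(2) the new point extends to an arc.

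By \eqref{psi} its special object is the $\Lambda$-module $E=L'/tL'$. This is generated at the vertices outside $\Sigma$, so it has no quotient in $\Sigma$.
If some $S_i$ is in $\Sigma$ then $L'_i\subset tL_i$. So $L/L'$ is a nonzero module of finite length, with all factors in $\Sigma$. The same is then true of the submodule $\Tor_1^{\C[[t]]}(L/L',\C)$ of $E$.
\end{proof}

\begin{prop}\label{finite}
A stable object is a factor of only finitely many points of $Y$.
\end{prop}

\begin{proof}
The points having $S$ as a factor form a closed set $Z_S\subset Y$, namely the image of the closed locus in $\cY$ where $\Hom(S,\ \cdot\ )\ne0$. Suppose that one of these sets contains an irreducible curve $Z$. We will produce a nonzero effective divisor of degree zero on $\wY$. \smallskip

\noindent\emph{Choice of objects.}
Let $D_1,\dots,D_m$ be the 2-dimensional components of $Y\setminus Y^s$. Let $\Sigma$ be the finite, nonempty set of stable objects $S$ for which $Z_S$ contains $Z$ or some $D_j$.
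Choose, one after another, $|\Sigma|+1$ general points of $Z$ and one general point of each $D_j$. Then each chosen point has a factor outside $\Sigma$, and any factor shared by two of them lies in $\Sigma$.

At each chosen point, and on each branch there, take an arc as in Lemma \ref{arcs}(2). The special objects over $Z$ all have subobjects in $\Sigma$. So two of them, $E$ and $E'$, lie over distinct points of $Z$ and contain the same $S\in\Sigma$.

Let $F$ be either $E$ or one of the special objects over the $D_j$. The image of any map from $F$ to $E'$ or to $E'/S$ is a quotient of $F$ with all factors in $\Sigma$, so it is zero. Similarly $\Hom(E',F)=0$. By Proposition \ref{homorth} we get $\Ext^1(F,E')=0$. The exact sequence
$$
\Hom(F,E'/S)\To\Ext^1(F,S)\To\Ext^1(F,E')
$$
now shows that $\Ext^1(F,S)=0$. Since also $\Hom(F,S)=0$, Serre duality gives
\begin{equation}\label{twoterm}
\Ext^2(S,F)=0=\Ext^3(S,F).
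\end{equation}

\noindent\emph{The divisor.}
By \eqref{chi0}, the stabilisers of closed points act trivially on $\det\RHom(S,\cU)^{-1}$. So it descends to a line bundle $L$ on $Y$ by \cite[Theorem 10.3]{Al}. Over $Y^s$ the complex $\RHom(S,\cU)$ is acyclic by Corollary \ref{factors}, which gives a trivialising section $s$ of $L|_{Y^s}$.

By \eqref{twoterm}, near $F$ the complex $\RHom(S,\cU)$ is a map between bundles in degrees 0 and 1, and $s$ is its determinant. So $s$ is regular along the arc through $F$, and vanishes at $t=0$ if $\Hom(S,F)\ne0$.
The arcs over the $D_j$ show that $s$ has no pole along any prime divisor of the normalisation of $Y$. It is therefore a regular section there. The arc through $E$ shows that it has a zero. Hence the pullback of $L$ to $\wY$ is represented by a nonzero effective divisor. \smallskip

\noindent\emph{Its degree.}
Let $\Gamma\subset\wY$ be a general complete intersection curve, and let $e$ be the class of $\RG(\Gamma,g^*\cU|_\Gamma)\in\cC$. Since $\RHom(S,\cU)$ has rank zero, Riemann-Roch gives
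$$
0<\deg L|_\Gamma=-\chi(S,e).
$$
But a point of $Y^s$ outside the image of $\Gamma$ is orthogonal to all the objects parameterised by $\Gamma$. So $\chi(P,e)=0$, and then $\chi(S,e)=0$ by \eqref{generic}. This is a contradiction.
\end{proof}

Together with Corollary \ref{factors}, this shows that for any factor $S$ the complex $\Phi(S)$ is supported over a finite subset of $Y$.

\section{The holomorphic 3-form}\label{trace}
A family of objects of $\cC$ over a smooth base has a Kodaira-Spencer map $\kappa$. Skew-symmetrising
$$
(u,v,w)\ \longmapsto\ \tr_\cC\big(\kappa(u)\kappa(v)\kappa(w)\big)
$$
gives a holomorphic 3-form on the base, which is unchanged if we twist the family by a line bundle. So we get a 3-form $\Omega_Y$ on $Y^s$. It is nowhere zero by Lemma \ref{smooth}. Its pullback to $\wY$ extends to a 3-form $\Omega$ on \emph{all} of $\wY$, because the family $g^*\cU$ is defined everywhere.

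For $E\in\cC$ and $a\in\Ext^3(E,E)$, the usual trace of $\wPhi(a)$ lies in $H^3(\cO_{\wY})$. Define
\begin{equation}\label{tau}
\tau(a)=\int_{\wY}\Omega\wedge\tr\wPhi(a).
\end{equation}
Like $\tr_\cC$, this satisfies $\tau(ab)=\tau(ba)$.

\begin{prop}\label{faithful}
For all $E,F\in\cC$, the pairing $\tau(ba)$ between $a\in\Ext^i(E,F)$ and $b\in\Ext^{3-i}(F,E)$ is perfect. In particular $\wPhi$ and $\Phi$ are faithful.
\end{prop}

\begin{proof}
By Serre duality there is a unique $c_E\in\End(E)$ such that $\tau(a)=\tr_\cC(c_Ea)$ for all $a\in\Ext^3(E,E)$. We must show that $c_E$ is invertible. For $a\in\Ext^i(E,F)$ and $b\in\Ext^{3-i}(F,E)$ we have
$$
\tr_\cC(b\,a\,c_E)=\tau(ba)=\tau(ab)=\tr_\cC(b\,c_F\,a),
$$
so $ac_E=c_Fa$.
The category $\cC$ is Krull-Schmidt, so we may assume that $E$ is indecomposable. Then $c_E$ is a scalar $\lambda_E$ plus a nilpotent. If $F$ is also indecomposable and $\Ext^*(E,F)\ne0$, the relation $ac_E=c_Fa$ forces $\lambda_E=\lambda_F$. Since $\cC$ is indecomposable, $\lambda_E$ is independent of $E$.

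So it is enough to find one object on which $\tau$ is nonzero. Take $P'\in Y^s$ over which $\wY\to Y$ is finite and \'etale. By Lemma \ref{smooth}, $\wPhi(P')$ is the sum of the skyscraper sheaves $\cO_x$ at the points $x$ over $P'$. For each $x$, a generator $a$ of $\Ext^3(P',P')$ maps to a generator of $\Ext^3(\cO_x,\cO_x)$. Since $\Omega(x)\ne0$, Serre duality on $\wY$ shows that $x$ makes a nonzero contribution to \eqref{tau}.
This contribution is a residue, which depends only on the formal neighbourhood of $x$ and the family over it. These are the same for all $x$, so $\tau(a)\ne0$.
\end{proof}

\begin{prop}\label{disjoint}
Distinct points of $Y$ have no common factor. Hence if $S$ is a factor of $y$ then $\Phi(S)$ is supported over $y$.
\end{prop}

\begin{proof}
If $\Phi(E)$ is supported over a finite set then $\wPhi(E)$ splits accordingly, so on $\Ext^3(E,E)$ we can write $\tau=\sum_{z\in Y}\tau_z$. We claim that
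\begin{equation}\label{claim}
\tau_z=0\ \text{ on }\ \Ext^3(E_y,E_y)\quad\text{for all }z\ne y.
\end{equation}

By Lemma \ref{arcs}(1) there is an arc $\Delta=\Spec\C[[t]]\to\cY$ with special object $E_y$. Applying $\wPhi$ to the family $\cU_\Delta$ gives a perfect complex on $\wY\times\Delta$. By Corollary \ref{factors} and Proposition \ref{finite}, its support lies over the disjoint union of the graph of $\Delta\to Y$ and finitely many points $(z,0)$ with $z\ne y$. The complex splits accordingly, and the summand over $(z,0)$ is killed by a power of $t$.

Any $a\in\Ext^3(E_y,E_y)$ extends over $\Delta$, because $\Ext^4(E_y,E_y)=0$. The trace of its action on the summand over $(z,0)$ is a $t$-torsion element of $H^3(\cO_{\wY})\otimes\C[[t]]$, so it vanishes. Restricting to $t=0$ proves \eqref{claim}.

Now suppose that $S$ is a factor of two distinct points. It is a summand of both polystable objects, so by \eqref{claim} every $\tau_z$ vanishes on $\Ext^3(S,S)$. This contradicts Proposition \ref{faithful}. The second statement follows from Corollary \ref{factors}.
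\end{proof}

\section{The equivalence}\label{equiv}
We return to the local model at $y$. Let $\cD_y\subset\cC$ be the triangulated subcategory generated by $S_1,\dots,S_r$. Its heart is the category of finite length $\Lambda$-modules.
By Proposition \ref{disjoint}, the adjunction \eqref{adj} restricts to
$$
\Phi_y\colon\cD_y\ \rightleftarrows\ D_{\mathrm{fl}}(A)\ \colon\Psi_y,
$$
and $\Psi_y$ is t-exact by \eqref{psi}.
Morphisms between complexes supported over $y$ can be computed after completing at $y$. So by Proposition \ref{faithful}, $\Phi_y$ is faithful on $\cD_y$. The unit of the adjunction is therefore a monomorphism, and monomorphisms in a triangulated category split. Thus
\begin{equation}\label{summand}
\text{every }E\in\cD_y\text{ is a direct summand of }\Psi_y\Phi_yE.
\end{equation}

\begin{prop}\label{LA}
The homomorphism $\rho\colon\Lambda\to A$ is an isomorphism.
\end{prop}

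\begin{proof}
Let $I\subset\Lambda$ be an open left ideal. Taking $H^0$ in \eqref{summand} shows that $\Lambda/I$ embeds in the restriction of an $A$-module. The annihilator in $A$ of the image of $1$ contains $A\rho(I)$ and has preimage $I$. Therefore
$$
\rho^{-1}\big(A\rho(I)\big)=I.
$$
The same then holds for all closed left ideals, as they are intersections of open ones. Continuous maps of pseudocompact vector spaces have closed image. So taking $I=0$ identifies $\Lambda$ with a closed subalgebra of $A$, and taking $I=\Lambda z$ gives $Az\cap\Lambda=\Lambda z$. In particular, if $z\in\Lambda$ is invertible in $A\otimes K$, then for $a\in A$,
\begin{equation}\label{pure}
az\in\Lambda\ \Longrightarrow\ a\in\Lambda.
\end{equation}

We next show that $\Lambda$ is closed under traces, using a device of Razmyslov's (see \cite{Ro}). Put $n=d^2$ and consider the Capelli polynomial
$$
f(x_1,\dots,x_n;u_0,\dots,u_n)=\sum_{\sigma\in\mathfrak S_n}\operatorname{sign}(\sigma)\,u_0x_{\sigma(1)}u_1\cdots x_{\sigma(n)}u_n.
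$$
It is alternating in the $x_i$, and $A\otimes K_j$ has dimension $n$. Left multiplication by $a$ on $A\otimes K_j$ has trace $d\tr(a)$, so
\begin{equation}\label{capelli}
\sum_{i=1}^nf(x_1,\dots,ax_i,\dots,x_n;u)=d\tr(a)\,f(x;u).
\end{equation}
The polynomial $f$ does not vanish identically on $d\times d$ matrices. Its values therefore span a nonzero ideal in the simple algebra $A\otimes K_j$, so they span all of it. By multilinearity and Lemma \ref{quiver}(3), the values of $f$ on $\Lambda$ already span.

Hence some $\C$-linear combination $z\in\Lambda$ of these values is invertible in every $A\otimes K_j$. For $a\in\Lambda$ we have $\tr(a)z\in\Lambda$ by \eqref{capelli}, so $\tr(a)\in\Lambda$ by \eqref{pure}.
Since $\Lambda$ is closed, Lemma \ref{quiver}(1) gives $R\subset\Lambda$.

Finally $\Lambda\otimes_RK=A\otimes_RK$ by Lemma \ref{quiver}(3). So any $a\in A$ is multiplied into $\Lambda$ by a nonzerodivisor of $R$, and $a\in\Lambda$ by \eqref{pure}.
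\end{proof}

Thus $\Psi_y$ is an equivalence on hearts. To pass to derived categories we use an effaceability argument; compare \cite{CHZ}.

\begin{prop}\label{localeq}
The functors $\Phi_y$ and $\Psi_y$ are inverse equivalences between $\cD_y$ and $D_{\mathrm{fl}}(A)$.
\end{prop}

\begin{proof}
Let $E_1,E_2$ lie in the heart of $\cD_y$, and take $a\in\Ext^j_\cC(E_1,E_2)$ with $j\ge1$. Complete it to an exact triangle $E\to E_1\to E_2[j]$, so that $H^0(E)\to E_1$ is onto.
Represent $\Phi_yE$ by a complex of finite length modules, and let $N$ be its module of cycles in degree zero. By \eqref{summand} we get a composition
$$
\Psi_yN\To\Psi_y\Phi_yE\To E\To E_1
$$
in which each arrow is surjective on $H^0$. This is a surjection onto $E_1$ in the heart, and it pulls $a$ back to zero.

So $\Ext^*_\cC(\ \cdot\ ,E_2)$ is a universal $\delta$-functor on the heart, as is the Yoneda Ext. The map between them induced by $\Psi_y$ is an isomorphism in degree zero, and so in all degrees. Thus $\Psi_y$ is fully faithful, and its image contains the generators $S_i$.
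\end{proof}

\begin{prop}\label{global}
The functor $\Phi\colon\cC\to\Lin(\cY)$ is an equivalence.
\end{prop}

\begin{proof}
As $Y$ is proper, the total Ext groups in $\Lin(\cY)$ are finite dimensional. So $\Phi$ has a left adjoint $\Phi^L$.
Let $S_i$ be a factor of $y$. By Propositions \ref{disjoint} and \ref{localeq}, $\Phi(S_i)$ is supported over $y$ and corresponds to the simple module $N_i$. So for $F\in\Lin(\cY)$,
\begin{equation}\label{test}
\RHom(F,\Phi S_i)=\RHom_A(F_y,N_i).
\end{equation}
The right hand side is dual to the multiplicity space of $V_i^\vee$ in the fibre of $F$ at $E_y$. If it vanishes for all $y$ and $i$, then $F=0$.

Putting $F=\Phi E$ in \eqref{test} and using \eqref{adj}, we see that $\Phi$ gives an isomorphism $\RHom(E,S)\to\RHom(\Phi E,\Phi S)$ for every $E\in\cC$ and every factor $S$.
So the cone $E'$ of the counit $\Phi^L\Phi E\to E$ is orthogonal to all factors. Then $\Phi E'=0$, and $E'=0$ by Proposition \ref{faithful}. Thus $\Phi$ is fully faithful.
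For any $F$, the cone of the unit $F\to\Phi\Phi^LF$ is now killed by $\Phi^L$, so it vanishes by \eqref{test}.
\end{proof}

It remains to recognise $\Lin(\cY)$ as the derived category of a noncommutative crepant resolution.

\begin{prop}\label{order}
The ring $R$ is normal and Gorenstein. The algebra $A$ is Cohen-Macaulay, with centre $R$ and global dimension $3$. The regular locus of $R$, the Azumaya locus of $A$ and the preimage of $Y^s$ all coincide.
\end{prop}

\begin{proof}
Choose a Noether normalisation $R_0=\C[[x_1,x_2,x_3]]\subset R$. We use \cite[Theorem 3.2]{IR}: \emph{if $A\supset R_0$ is a finite $R_0$-algebra and $[3]$ is a Serre functor for $D_{\mathrm{fl}}(A)$, then $A$ is Cohen-Macaulay of global dimension $3$, and $A\cong\Hom_{R_0}(A,R_0)$ as bimodules.} This applies by Proposition \ref{localeq}.
The retraction $\frac1d\tr\colon A\to R$ shows that $R$ is Cohen-Macaulay. It also shows that $R$ is the centre of $A$, since the centre lies in $K$.

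Rewrite the bimodule isomorphism as $A\cong\Hom_R(A,\omega_R)$, and let $\ell$ be the image of $1$. Then $\ell(ab)=\ell(ba)$. Working over $K$, it follows that $\ell=\omega\tr$, where $\omega=\ell(1)/d\in\omega_R$. For any $\omega'\in\omega_R$ we have $\omega'\tr=\ell(a\,\cdot\,)$ for some $a\in A$, and evaluating at 1 gives $\omega'\in R\omega$. So $R$ is Gorenstein, and the trace form gives an isomorphism
\begin{equation}\label{selfdual}
A\ \cong\ \Hom_R(A,R).
\end{equation}

Let $\mathfrak q\subset R$ be a prime of height one, and let $R'$ be the normalisation of $R_{\mathfrak q}$. The $A_{\mathfrak q}$-module $H=R'A_{\mathfrak q}$ is torsion free, so by \eqref{selfdual},
$$
\Ext^{>0}_{A_{\mathfrak q}}(H,A_{\mathfrak q})=\Ext^{>0}_{R_{\mathfrak q}}(H,R_{\mathfrak q})=0.
$$
Since $H$ has finite projective dimension, it is projective. Its $A_{\mathfrak q}$-linear endomorphisms therefore have traces in $R_{\mathfrak q}$. Multiplication by $c\in R'$ has trace $dc$, so $R'=R_{\mathfrak q}$. By Serre's criterion $R$ is normal.

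Now let $\mathfrak q$ be any prime. If $R_{\mathfrak q}$ is regular then $A_{\mathfrak q}$ is free. By \eqref{selfdual} its trace form is nondegenerate modulo $\mathfrak q$, so it is Azumaya.
If $A_{\mathfrak q}$ is Azumaya, it acts irreducibly on the $d$-dimensional space $V_x$ for each geometric point $x$ of $W$ over $\mathfrak q$. The stabiliser of $x$ commutes with this action, so it is $\Gm$, and $\mathfrak q$ lies over $Y^s$. Finally, $Y^s$ is smooth by Corollary \ref{factors}.
\end{proof}

The slice theorem gives a presentation $\cY_U=[W_U/G]$ over an affine \'etale neighbourhood $U$ of $y$. So $V$ is defined over $U$, as is the algebra $A_U=\End(V)$. We define $\Lin(\cY_U)$ just as before; these categories form an \'etale sheaf on $Y$.

\begin{lem}\label{spread}
After shrinking $U$, the functor $F\mapsto\pi_*(V\otimes F)$ is an equivalence $\Lin(\cY_U)\simeq D(A_U)$, and $A_U$ is a noncommutative crepant resolution of $U$.
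\end{lem}

\begin{proof}
Let $y'\in U$ correspond to $\bigoplus_{j=1}^{r'}S'_j\otimes V'_j$, with stabiliser $G'=\prod\GL(V'_j)$. We claim that, once $U$ is small enough, $V|_{G'}$ is a sum of copies of the $V'_j$ in which each one occurs.

Let $E_0$ be a generator of $\cC$. After shrinking $U$, the complex $\Phi(E_0)$ is built from the $V_i^\vee$ over all of $U$. Its fibre at $y'$ contains the dual of every $V'_j$. So every $V'_j$ occurs in $V$.

By Lemma \ref{quiver}(2), after shrinking again the matrix entries of elements of $A_U$ generate $\cO(W_U)$ over $\cO(U)$. So $W_U$ is closed in the product of $U$ with the representation space of a finite quiver, and the closed orbit over $y'$ is a semisimple representation. Its stabiliser $G'$ has one general linear factor for each isotypic component. So the number of distinct irreducible $G'$-representations in $V$ is the dimension $r'$ of the centre of $G'$. This proves the claim.

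By the claim, the completion of $A_U$ at $y'$ is Morita equivalent to the algebra $A$ attached to $y'$. So $A_U$ is a noncommutative crepant resolution by Proposition \ref{order}. The claim also shows that $V^\vee\in\Lin(\cY_U)$. For $F\in\Lin(\cY_U)$, the evaluation map $V^\vee\otimes^L_{A_U}\pi_*(V\otimes F)\to F$ is an isomorphism after completing at each $y'$, by the minimal model of Section \ref{local}. This gives the equivalence.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{perturb} we may assume that stability is generic. Propositions \ref{global} and \ref{order} and Lemma \ref{spread} give part (2). They also show that $Y$ is normal and Gorenstein, with smooth locus $Y^s$.

The form $\Omega_Y$ trivialises $\omega_Y$ over $Y^s$, and so over $Y$. Its pullback to $\wY$ is regular. Given a resolution of $Y$, blow up $\wY$ until it maps to the resolution, and take the trace of $\Omega$ along this generically finite map. This shows that $\Omega_Y$ is regular on the resolution. Thus $Y$ has canonical singularities.

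For $\Q$-factoriality, let $D$ be a Weil divisor on $Y$. The object $\Phi(E_0)$ is nonzero at the generic point. Taking the reflexive hull of one of its cohomology modules gives a nonzero reflexive $\A$-module $F$. Let $F(D)$ be the reflexive hull of $F\otimes\cO_Y(D)$.
As objects of $\Lin(\cY)$, these have the same rank $k>0$. So $[F(D)]-[F]=\Phi(e)$ for a class $e$ with $\chi(e,P)=0$. By \eqref{generic} the stabilisers of closed points act trivially on $\det\Phi(e)$, which therefore descends to a line bundle on $Y$. Over $Y^s$ it is $\cO(kD)$, so $kD$ is Cartier.
\end{proof}

\section{Fibrations and small resolutions}\label{fib}

\begin{proof}[Proof of Theorem B]
Give $N$ its reduced structure. Pushing sheaves forward from the fibres gives an injective map from $N$ to a projective moduli space $M$ of Gieseker semistable sheaves on $X$. Let $Y_0$ be the image.

Let $P$ be a general point of $N$. It is a stable sheaf on a smooth fibre $X_b$ with trivial canonical bundle. We have $\chi_{X_b}(P,P)=0$. This is automatic for a curve. For a surface it holds because the moduli space of stable sheaves on $X_b$ has dimension $2-\chi_{X_b}(P,P)$ at $P$ by \cite{Mu1}, and this dimension is $2$.

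Let $E$ be another point of $N$. If it lies on a different fibre then it is orthogonal to $P$. If it lies on $X_b$ then $\chi_{X_b}(P,E)=0$, because $N_b$ is connected. There are no homomorphisms in either direction, so $\Ext^*_{X_b}(P,E)=0$ by Serre duality. The Koszul resolution of $\cO_{X_b}$ then gives $\Ext^*_X(P,E)=0$.

So Theorem A applies. The resulting $Y$ is projective over $M$, and hence projective. As $Y$ is normal and $N\to Y_0$ is finite and birational, $Y\to Y_0$ factors through $N$.

For $n\gg0$ the complex $\mathcal V=\Phi(\cO_X(-n))$ is a vector bundle, and at each closed point its fibre contains every $V_i^\vee$. So the last paragraph of the proof of Lemma \ref{spread} applies globally, with $\A=\pi_*\mathscr End(\mathcal V^\vee)$. Finally $H^1(\cO_Y)$ is a direct summand of
\[
H^1(\A)=\Ext^1(\mathcal V,\mathcal V)=H^1(\cO_X).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem C]
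The singular points of $Y$ are isolated. At each one, we first show that the multiplicities $d_i$ are coprime.
By purity, the Brauer class of $A$ extends from the punctured spectrum of $R$ to a small resolution of $\Spec R$. The closed fibre of this resolution is a curve, so its Brauer group vanishes, by the Kummer sequence and proper basechange. Thus $A\otimes K$ has a module of dimension $d$ over $K$. An $A$-lattice in it has a finite resolution by sums of the indecomposable projectives, which have ranks $dd_i$. So $\gcd(d_i)=1$.

We can therefore choose integers $\theta_i$ with $\sum\theta_id_i=0$ such that $\sum\theta_id_i'\ne0$ for every smaller nonzero dimension vector $(d_i')$. Remove from $\cY$ the $\theta$-unstable objects over each singular point, and call the result $\cY^\circ$. \'Etale locally this is the stable locus in $[W_U/G]$ for the character $\prod\det(V_i)^{\theta_i}$, by \cite{Ki}. So $\cY^\circ$ is a $\Gm$-gerbe over an algebraic space $\hY$, proper and birational over $Y$.

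Distinct objects of $\cY^\circ$ have no homomorphisms between them. This follows from Proposition \ref{disjoint} if they lie over different points of $Y$, and from $\theta$-stability otherwise. So they are orthogonal by Proposition \ref{homorth}. The proof of Lemma \ref{smooth} now shows that $\hY$ is smooth, and that $\Phi^\circ=\Phi(\ \cdot\ )|_{\cY^\circ}$ takes these objects to skyscraper sheaves.

Choosing the map \eqref{alt} to land in $\cY^\circ$, Proposition \ref{faithful} shows that $\Phi^\circ$ is faithful. So the proof of Proposition \ref{global} applies, with the objects of $\cY^\circ$ in place of the factors. It shows that $\Phi^\circ$ is an equivalence onto the category of perfect complexes of weight $-1$ on the gerbe. This is $D(\hY,\alpha)$ for the corresponding class $\alpha$.

Let $L$ be a line bundle on $\hY$, and let $F$ be an $\alpha$-twisted sheaf of rank $k>0$. Then $[F\otimes L]-[F]=\Phi^\circ(e)$ with $\chi(e,P)=0$. As in the proof of Theorem A, its determinant $L^k$ is pulled back from $Y$.
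If $L$ is the line bundle of an exceptional divisor, then $L^k$ comes from a line bundle on $Y$ which is trivial away from finitely many points, and so is trivial. This is impossible, so $\hY\to Y$ is small.
If $Y$ is singular then some curve is contracted, and every line bundle has degree zero on it. Thus $\hY$ is Moishezon but not projective, and so not K\"ahler.
\end{proof}

\begin{rmk}
The algebra $\A$ is really needed in Theorem B. Let $F$ be a K3 surface with a symplectic involution $\iota$, let $C$ be an elliptic curve with a point $p$ of order 2, and consider the genus one fibration
$$
X=(F\times C)\big/(\iota,+p)\ \To\ F/\iota.
$$
Its Jacobian is birational to $F/\iota\times C^\vee$. Translation by $p$ multiplies the Poincar\'e bundle by a nontrivial 2-torsion line bundle on $C^\vee$, with class $\psi\in H^1(C^\vee,\Z/2)$. So the generic Brauer class is the cup product of $\psi$ with the class of the double cover $F\to F/\iota$. Along the exceptional divisor over $\{\text{node}\}\times C^\vee$ its residue is $\psi\ne0$. It therefore extends to no smooth proper model of the Jacobian.
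\end{rmk}

\begin{rmk}
In Theorem A it is not enough for two \emph{general} objects to be orthogonal. Let $C$ be a $(-1,-1)$-curve in a simply connected Calabi-Yau 3-fold $X$. For $x\notin C$, the ideal sheaf $I_{C\cup x}$ is a shift of the image of $\cO_x$ under the spherical twist in $I_C$. So these sheaves are pairwise orthogonal. But the closure of this family in the moduli space of stable sheaves has normalisation $\Bl_CX$, whose canonical bundle is not trivial.
\end{rmk}

\begin{rmk}
The number 3 entered through the two-term complexes of Section \ref{orth}, and the corresponding statement in dimension 4 is false. Let $\Z/2$ act by $-1$ on an abelian fourfold $T$. The equivariant derived category is $CY_4$, and a free orbit is orthogonal to every other $\Z/2$-cluster. But the moduli space of clusters is the blow up of $T/\pm1$ in its singular points, which is not crepant.
\end{rmk}

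\begin{thebibliography}{KKSS}

\bibitem[Ad]{Ad} N. Addington, \emph{The derived category of the intersection of four quadrics}, arXiv:0904.1764, and \emph{Spinor sheaves and complete intersections of quadrics}, Ph.D. thesis, University of Wisconsin-Madison, 2009.

\bibitem[Al]{Al} J. Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013), 2349--2402.

\bibitem[AHR]{AHR} J. Alper, J. Hall and D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020), 675--738.

\bibitem[AHH]{AHH} J. Alper, D. Halpern-Leistner and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. \textbf{234} (2023), 949--1038.

\bibitem[As]{As} P. Aspinwall, \emph{A point's point of view of stringy geometry}, J. High Energy Phys. (2003), no. 1, 002.

\bibitem[Ba]{Ba} A. Bayer, \emph{Polynomial Bridgeland stability conditions and the large volume limit}, Geom. Topol. \textbf{13} (2009), 2389--2425. arXiv:0712.1083.

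\bibitem[B$^+$]{BLM} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and P. Stellari, \emph{Stability conditions in families}, Publ. Math. I.H.E.S. \textbf{133} (2021), 157--325.

\bibitem[BES]{BES} D. Bejleri, E. Elmanto and M. Satriano, \emph{Proper splittings and projectivity for good moduli spaces}. arXiv:2408.11057.

\bibitem[Br]{Br} T. Bridgeland, \emph{Flops and derived categories}, Invent. Math. \textbf{147} (2002), 613--632.

\bibitem[BI]{BI} T. Bridgeland and S. Iyengar, \emph{A criterion for regularity of local rings}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006), 723--726.

\bibitem[BKR]{BKR} T. Bridgeland, A. King and M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. \textbf{14} (2001), 535--554.

\bibitem[BM]{BM} T. Bridgeland and A. Maciocia, \emph{Fourier-Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. \textbf{11} (2002), 629--657. math.AG/9908022.

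\bibitem[CT]{CT} J. R. Calabrese and R. P. Thomas, \emph{Derived equivalent Calabi-Yau 3-folds from cubic 4-folds}, Math. Ann. \textbf{365} (2016), 155--172.

\bibitem[Ca1]{Ca1} A. C\u ald\u araru, \emph{Derived categories of twisted sheaves on elliptic threefolds}, J. Reine Angew. Math. \textbf{544} (2002), 161--179. math.AG/0012083.

\bibitem[Ca2]{Ca2} A. C\u ald\u araru, \emph{Non-fine moduli spaces of sheaves on K3 surfaces}, Int. Math. Res. Not. (2002), 1027--1056. math.AG/0108180.

\bibitem[CHZ]{CHZ} X.-W. Chen, Z. Han and Y. Zhou, \emph{Derived equivalences via HRS-tilting}, Adv. Math. \textbf{354} (2019), 106749.

\bibitem[DP]{DP} R. Donagi and T. Pantev, \emph{Torus fibrations, gerbes, and duality}, Mem. Amer. Math. Soc. \textbf{193} (2008), no. 901.

\bibitem[Ga]{Ga} P. Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France \textbf{90} (1962), 323--448.

\bibitem[HS]{HS} M. Hartlieb and S. Shah, \emph{Twisted Arinkin transforms and derived categories of moduli spaces on Kuznetsov components}. arXiv:2603.11350.

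\bibitem[IR]{IR} O. Iyama and I. Reiten, \emph{Fomin-Zelevinsky mutation and tilting modules over Calabi-Yau algebras}, Amer. J. Math. \textbf{130} (2008), 1087--1149.

\bibitem[KKSS]{KKSS} S. Katz, A. Klemm, T. Schimannek and E. Sharpe, \emph{Topological strings on non-commutative resolutions}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem[Ki]{Ki} A. King, \emph{Moduli of representations of finite dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

\bibitem[Ku]{Ku} A. Kuznetsov, \emph{Scheme of lines on a family of 2-dimensional quadrics: geometry and derived category}, Math. Z. \textbf{276} (2014), 655--672.

\bibitem[La]{La} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975), 88--110.

\bibitem[LP]{LP} L. Le Bruyn and C. Procesi, \emph{Semisimple representations of quivers}, Trans. Amer. Math. Soc. \textbf{317} (1990), 585--598.

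\bibitem[Mu1]{Mu1} S. Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. \textbf{77} (1984), 101--116.

\bibitem[Mu2]{Mu2} S. Mukai, \emph{On the moduli space of bundles on K3 surfaces, I}, in Vector Bundles on Algebraic Varieties, Oxford University Press (1987), 341--413.

\bibitem[Ro]{Ro} L. Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.

\bibitem[Si]{Si} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety, I}, Publ. Math. I.H.E.S. \textbf{79} (1994), 47--129.

\bibitem[SV]{SV} \v S. \v Spenko and M. Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. \textbf{210} (2017), 3--67.

\bibitem[Th]{Th} R. P. Thomas, \emph{A holomorphic Casson invariant for Calabi-Yau 3-folds, and bundles on K3 fibrations}, J. Differential Geom. \textbf{54} (2000), 367--438.

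\bibitem[To]{To} Y. Toda, \emph{Moduli stacks of semistable sheaves and representations of Ext-quivers}, Geom. Topol. \textbf{22} (2018), 3083--3144.

\bibitem[TV]{TV} B. To\"en and M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007), 387--444.

\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Non-commutative crepant resolutions}, in The Legacy of Niels Henrik Abel, Springer (2004), 749--770.

\end{thebibliography}

\end{document}
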